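\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.3cm,right=3.3cm,top=4cm,bottom=4cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{construction}[lemma]{Construction}
\newtheorem{example}[lemma]{Example}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IQbar}{\overline{\mathbb{Q}}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\hhat}{\widehat{h}}
\newcommand{\Gbar}{\overline{G}}
\newcommand{\Tbar}{\overline{T}}
\newcommand{\cG}{\mathcal{G}}
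\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ba}{\mathbf{a}}

\begin{document}

\title[An Arithmetic Bounded Height Theorem]{An Arithmetic Bounded Height Theorem for Semiabelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the Bounded Height Theorem of Habegger and K\"uhne, a point of large height on a small algebraic subgroup of a semiabelian variety $G$ avoids the non-anomalous part of a given subvariety. We show that such a point is not even congruent to the subvariety to a large modulus. If the codimension of the subgroup exceeds the dimension of a subvariety $Z$, then the g.c.d.\ height of the point relative to $Z$, taken on a suitable compactification, is at most $\varepsilon$ times its height, unless the point has bounded height in one of finitely many non-zero quotients of $G$. There is no non-degeneracy hypothesis on $Z$ and no bound on the degree of the point. The condition on the codimension is optimal, and the precise statement contains the Bounded Height Theorem. As an application, a Bugeaud--Corvaja--Zannier inequality holds uniformly along every transverse curve in every semiabelian variety.
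\end{abstract}

\maketitle

Let $G$ be a semiabelian variety over $\IQbar$, and write $G^{[s]}$ for the union of its algebraic subgroups of codimension at least $s$. Given a subvariety $X\subseteq G$, let $X^{(s)}$ be the set of $x\in X$ such that
\[
\dim_x(X\cap(x+B))>\max\{0,s-\codim_G(B)\}
\]
for some connected algebraic subgroup $B$. The following theorem was conjectured for tori by Bombieri, Masser, and Zannier \cite{BMZ}. It is due to Habegger for tori \cite{HabT} and abelian varieties \cite{HabA}, and to K\"uhne \cite{Kuehne} in general.

\begin{theorem}\label{thm:bhc}
The height is bounded on $(X\setminus X^{(s)})(\IQbar)\cap G^{[s]}$.
\end{theorem}

Many statements of the form ``$x$ does not lie on $Z$'' have a stronger arithmetic form, which says that the equations of $Z$ take values at $x$ with a small greatest common divisor. The model is the inequality
\begin{equation}\label{eq:bcz}
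\log\gcd(a^n-1,b^n-1)\leq\varepsilon n\qquad(n\geq n_0(a,b,\varepsilon))
\end{equation}
of Bugeaud, Corvaja, and Zannier \cite{BCZ} for multiplicatively independent integers $a,b\geq2$. Corvaja and Zannier \cite{CZ} and Levin \cite{Levin} extended it to finitely generated subgroups of tori. Silverman \cite{Sil05} related it to Vojta's conjecture for blow-ups and predicted its abelian analogue. For function fields, see \cite{AR} and \cite{Gao}. The cited results over number fields rest on the Subspace Theorem and concern one fixed group of finite rank, so they are arithmetic forms of the Mordell--Lang theorem. In this article we prove the arithmetic form of Theorem \ref{thm:bhc}. Here the points have unbounded degree and generate a group of infinite rank.

We need some notation. Let $T$ be the toric part of $G$, choose a smooth projective toric compactification $\Tbar$, and embed $\Gbar=G\times^T\Tbar$ in a projective space. Let $h$ be the Weil height. Let $Z\subseteq\Gbar$ be the zero locus of a non-zero tuple $f=(f_0,\dots,f_m)$ of forms of degree $\delta$, and let $h(f)$ be the projective height of the vector of all their coefficients. The \emph{g.c.d.\ height} is
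\[
h_Z(x)=\delta h(x)-h(f_0(x):\dots:f_m(x)),
\]
with $h_Z(x)=\infty$ for $x\in Z$. For fixed $f$, it agrees up to a bounded function with Silverman's height \cite{Sil87} relative to the subscheme cut out by $f$.

Congruences with the boundary of $\Gbar$ also contribute to $h_Z$, and we account for them as follows. Each $T$-orbit $O=T/T_O$ of $\Tbar$ gives a stratum $G/T_O$ of $\Gbar$ and a map $q_O:G\to G/T_O\subseteq\Gbar$. We set
\[
Z^\sharp=\bigcup_O q_O^{-1}(Z)\subseteq G.
\]
If $G$ is abelian, then $Z^\sharp=Z$. In general, $\dim Z^\sharp=\dim Z$ when $Z$ meets all strata properly. For the closure of any given subvariety of $G$, this can be arranged by the choice of $\Tbar$ (see \cite{Tevelev} for tori and the remark after Lemma \ref{lem:displacement} in general). Finally, we fix a Weil height on each quotient $G/B$ and write $h_{G/B}(x)$ for the height of the image of $x$. The empty set has negative dimension.

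\begin{theorem}\label{thm:main}
Given $\delta,m\geq1$ and $\varepsilon>0$, there are a constant $c$ and a finite set $\mathcal B$ of non-zero connected algebraic subgroups of $G$ with the following property. Let $f$ and $Z$ be as above, let $0\leq s\leq\dim G$ and $b\in G(\IQbar)$, and put $\eta_0=1+h(f)+h(b)$. If $x\in G^{[s]}(\IQbar)+b$ satisfies
\[
h_Z(x)\geq\varepsilon h(x)\quad\text{and}\quad h(x)>c\eta_0,
\]
then there is some $B\in\mathcal B$ such that
\begin{equation}\label{eq:main}
h_{G/B}(x)\leq c\eta_0\quad\text{and}\quad\dim(Z^\sharp\cap(x+B))\geq\max\{0,s-\codim_G(B)\}.
\end{equation}
If $x\in Z$, then $B$ can be chosen so that moreover
\begin{equation}\label{eq:exact}
\dim_x(Z\cap(x+B))>\max\{0,s-\codim_G(B)\}.
\end{equation}
\end{theorem}

If $s>\dim Z^\sharp$, then \eqref{eq:main} forces $B\neq G$. Thus, for fixed $Z$, \emph{the inequality $h_Z\leq\varepsilon h$ holds on all of $G^{[\dim Z^\sharp+1]}(\IQbar)$, apart from cosets of bounded height of finitely many proper subgroups.} The codimension cannot be lowered, and infinitely many cosets may be needed (Examples \ref{ex:codim} and \ref{ex:cosets}).

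The case $x\in Z$ contains Theorem \ref{thm:bhc}. Since the bounds are linear in $h(b)$, it also contains K\"uhne's version for height cones. It retains its content on the anomalous locus, where it bounds the height of the relevant coset.

We single out two applications of the case $x\notin Z$. In both, $f$ is fixed.

\begin{theorem}\label{thm:pencil}
Let $C\subseteq G$ be an irreducible curve that lies in no translate of a proper algebraic subgroup, and assume $\dim Z^\sharp\leq\dim G-2$. For every $\varepsilon>0$ there is a constant $c$ such that $h_Z(nP)\leq\varepsilon h(nP)$ for all $n\geq c$ and all $P\in C(\IQbar)$ with $h(P)\geq c$.
\end{theorem}

For instance, $\gcd(a^n-1,(a+1)^n-1)\leq a^{\varepsilon n}$ as soon as both $a$ and $n$ exceed a constant that depends only on $\varepsilon$. In \eqref{eq:bcz}, the threshold depends on the base. For a product of two elliptic curves, Theorem \ref{thm:pencil} gives the same uniform estimate for pairs of elliptic divisibility sequences.

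\begin{theorem}\label{thm:lacunary}
Let $G=\Gm^t$ and assume $\dim Z^\sharp\leq t-2$. For every $\varepsilon>0$ there are a constant $c$ and finitely many hyperplanes of $\IQ^t$ such that $h_Z(x)\leq\varepsilon h(x)$ for $x=(\alpha^{n_1},\dots,\alpha^{n_t})$, whenever $\alpha\in\IQbar^\times$ has $h(\alpha)\geq c$ and $(n_1,\dots,n_t)\in\IZ^t$ lies on none of the hyperplanes.
\end{theorem}

This is an arithmetic counterpart of the theorem of Bombieri and Zannier on common roots of two lacunary polynomials \cite[Appendix]{Schinzel}.

The closest earlier results concern the case $x\in Z$ for degenerate $Z$. In tori, there is the bounded height theorem in pencils of Amoroso, Masser, and Zannier \cite{AMZ}. Multiples of a curve in an abelian variety are treated in \cite{BDK}. For abelian $G$ and fixed $Z$ and $b$, the case $x\in Z$ is essentially the part of OpenAI's proof of the abelian Zilber--Pink conjecture \cite{OpenAI} in which all height scales are unbounded. We take from there the decomposition of a point by height scales and the passage to a limiting projector.

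Theorem \ref{thm:main} is a result about large heights only. It does not analyze the exceptional cosets any further. In particular, it proves neither the semiabelian Zilber--Pink conjecture nor \eqref{eq:bcz} for a fixed pair $(a,b)$. The constants come from a compactness argument, and we do not claim that they are effective.

The proof has three steps. First, a sequence of counterexamples is split into images $x_1,\dots,x_r$ in successive quotients of $G$, whose heights have different orders of magnitude. Each $x_\ell$ lies on a smallest variety $X_\ell$ of bounded degree and negligible height. In Section \ref{sec:product} we show that a line bundle of large volume over $X=\prod X_\ell$ has almost non-negative height at $(x_1,\dots,x_r)$. This is Vojta's method in the form given to it by Faltings \cite{Faltings}, R\'emond \cite{Remond}, and Dill \cite{Dill}. We need a version for line bundles that are not nef, and we give a full proof.

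Second, we apply this to the line bundles that K\"uhne attaches to pairs of a toric and an abelian homomorphism. The two components have to be rescaled differently, in a way that no endomorphism of $G$ realizes. Section \ref{sec:intersection} shows that the intersection numbers are nevertheless exactly homogeneous.

Third, the subgroups through our points yield in the limit a linear relation of some rank $\nu$ on $X$. Counting sections that vanish along a divisor $E$, we find that the points can be arithmetically close to $E$ only if $E$ is large enough to carry rank $\nu$ (Proposition \ref{prop:key}). We use this twice. For a hyperplane section, and together with Ax's Theorem, it shows that $\nu$ is as large as possible. For the divisor above $Z$, it then gives \eqref{eq:main}.

\medskip
\textbf{Notations and conventions.} \textit{Heights.} Heights are absolute and logarithmic. The symbol $\sum_v$ denotes the normalized sum over the places of a number field containing the data. For a non-zero tuple, $h$ is the projective height. We fix an embedding $\IQbar\subset\IC$.

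\textit{Line bundles.} We write line bundles additively and denote numerical equivalence by $\equiv$. A modification is a birational morphism from a normal projective variety, and pullbacks to modifications are not displayed. The volume $\vol$ is as in \cite[Section 2.2.C]{Laz}.

\textit{Tangent spaces.} Tangent spaces of subvarieties of $G$ are translated into $\Lie G$.

\section{Preliminaries on Semiabelian Varieties}\label{sec:prelim}

\subsection{Characters}
Let $\pi:G\to A$ be the abelian quotient. A character $\chi$ of $T$ determines an algebraically trivial line bundle $Q_\chi$ on $A$ and a nowhere vanishing section $s_\chi$ of $\pi^\ast Q_\chi$. In a local trivialization $G|_U=U\times T$, this section is $\chi$ times a frame of $Q_\chi|_U$. The canonical metrics give homomorphisms $\lambda_{\chi,v}=\log\Vert s_\chi\Vert_v$ from $G(\IQbar)$ to $\IR$. They are additive in $\chi$ and functorial in $G$ (see \cite[Proposition 2.6]{Vojta}). At our complex place, we get a pluriharmonic homomorphism $\lambda_\chi:G(\IC)\to\IR$.

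Choose a very ample $N$ on $A$ such that $N+Q_\chi$ is very ample. Let $q$ be a basis of $H^0(N)$, and let $p$ be a basis of $H^0(N+Q_\chi)$ divided by $s_\chi$. Both are tuples of sections of $\pi^\ast N$, and
\begin{equation}\label{eq:pq}
\left|\lambda_{\chi,v}-\log\frac{\max_j|q_j|_v}{\max_j|p_j|_v}\right|\leq c_v,\qquad\sum_vc_v<\infty.
\end{equation}

\subsection{Real homomorphisms}
Following the idea of \cite{Kuehne}, we call \emph{any} element of
\[
(\Hom(T,T')\otimes\IR)\times(\Hom(A,A')\otimes\IR)
\]
a \emph{real homomorphism} $G\to G'$, regardless of the extension classes. Rational homomorphisms are defined in the same way. For $a>0$, let $\langle a\rangle$ be the real endomorphism $(a,\sqrt a)$.

The invariant forms $2\partial\lambda_\chi$ and the map $d\pi$ identify $\Lie G_\IC$ with $\Lie T_\IC\oplus\Lie A_\IC$, functorially in $G$. Hence each real homomorphism $\phi$ has a differential $d\phi$, which determines it. By Poincar\'e reducibility, $\phi$ factors through $G/B$ if $d\phi$ vanishes on $\Lie B$, and the inclusion of a connected subgroup has a real left inverse.

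Real homomorphisms also act on pairs $\xi=(\xi_{\rm tor},\xi_{\rm ab})$, where $\xi_{\rm ab}\in A(\IQbar)\otimes\IR$ and $\xi_{\rm tor}$ is a finitely supported function from the places of some number field to $\Hom(\Gm,T)\otimes\IR$. A point $x\in G(\IQbar)$ gives such a pair through $(\lambda_{\chi,v}(x))_{\chi,v}$ and $\pi(x)$. We fix a norm and a symmetric ample $N$ and put
\[
\hhat(\xi)=\sum_v\Vert\xi_{\rm tor}(v)\Vert+\hhat_N(\xi_{\rm ab}).
\]
Then $1+\hhat\asymp1+h$ on $G(\IQbar)$, and
\begin{equation}\label{eq:hhat}
\hhat(\xi+\xi')\leq2\hhat(\xi)+2\hhat(\xi'),\qquad
\hhat(\phi\xi)\ll(|\phi|+|\phi|^2)\hhat(\xi),\qquad
\hhat(\langle a\rangle\xi)=a\hhat(\xi).
\end{equation}
The middle estimate follows by writing $\phi$ in a basis. Its constant depends only on $G$, $G'$ and the chosen norms.

\begin{lemma}\label{lem:projector}
Let $\phi:G\to G'$ be a real homomorphism.
\begin{enumerate}
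\item[(a)] There is an idempotent real endomorphism $p=\phi'\circ\phi$ of $G$ with $\ker dp=\ker d\phi$. It can be taken from a compact set of idempotents that depends only on $G$.
\item[(b)] There is a real endomorphism $p'$ of $G'$ with $\ker dp'=\operatorname{im}d\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Polarizations and scalar products define adjoints. The real endomorphisms form a finite-dimensional algebra with a positive involution, so every one-sided ideal is generated by a self-adjoint idempotent. These idempotents form a compact set. For (a), take the generator of the left ideal $\{\phi'\circ\phi\}$, which contains $\phi^\ast\phi$. For (b), take $1-e$, where $e$ generates the right ideal $\{\phi\circ\phi'\}$, which contains $\phi\phi^\ast$.
\end{proof}

\section{Heights along Sequences}\label{sec:sequences}

Fix a non-principal ultrafilter on $\mathbb N$. Until the end of Section \ref{sec:proof}, numbers, points and polynomials may depend on a suppressed index $n$. Assertions are meant for almost all $n$. Limits and the symbols $o,O,\ll,\asymp$ refer to the ultrafilter. An object is \emph{fixed} if it does not depend on $n$. The resulting limit heights are those studied in \cite{GVF}, but we need only the following elementary facts.

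Let $\Omega$ be the ultrapower of $\IQbar$. It is algebraically closed and has the cardinality of the continuum. We fix an isomorphism $\Omega\simeq\IC$ over $\IQbar$, which is used only for geometric arguments. If $\eta\to\infty$, then
\[
F(\eta)=\{\alpha\in\Omega\mid h(\alpha)=o(\eta)\}
\]
is an algebraically closed subfield. A finite collection of varieties, maps and sections over $F(\eta)$ is represented by a sequence of such collections over $\IQbar$, described by polynomials of bounded degree and height $o(\eta)$. Dimensions, irreducibility, smoothness, polynomial identities and any finite list of intersection numbers carry over to almost all $n$. We use the same letter for both objects.

\begin{construction}[$X$, $Y$, $\mu$]\label{con:system}
A \emph{system} consists of a number $R$ and, for $1\leq\ell\leq r$, of a fixed semiabelian variety $G_\ell$, a point $x_\ell\in G_\ell(\Omega)$, and an integer $a_\ell$ that is a power of $4$. Here $r\geq1$ is fixed, and the numbers $\eta_\ell=R/a_\ell$ must satisfy
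\[
h(x_\ell)\asymp\eta_\ell,\qquad\eta_{\ell+1}=o(\eta_\ell),\qquad\eta_r\to\infty.
\]
In particular, $a_\ell=o(R)$. Let $F_\ell=F(\eta_\ell)$ and let $X_\ell\subseteq G_\ell$ be the smallest $F_\ell$-subvariety containing $x_\ell$. Its dimension $d_\ell$ is positive, since $x_\ell$ is not $F_\ell$-rational. The connected subgroup $S_\ell$ generated by $X_\ell-X_\ell$ is defined over $\IQbar$, like every algebraic subgroup of $G_\ell$.

Choose a smooth projective $F_\ell$-variety $Y_\ell$ with a birational morphism onto the closure of $X_\ell$ in a compactification $\Gbar_\ell$, such that the preimage of the boundary has simple normal crossings. We regard $x_\ell$ also as a point of $Y_\ell$. Put
\[
\cG=\prod G_\ell,\quad\cS=\prod S_\ell,\quad X=\prod X_\ell,\quad Y=\prod Y_\ell,\quad D=\sum d_\ell,\quad\ba=\prod a_\ell^{d_\ell},
\]
and $\underline x=(x_\ell)_\ell$, $\xi=(\langle a_\ell\rangle x_\ell)_\ell$. Then $\hhat(\xi)=O(R)$.

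Every line bundle $P$ on $Y_\ell$ is a difference of two globally generated ones. Generating sections over $F_\ell$ thus define a height $h_P(x_\ell)=O(\eta_\ell)$. By the Nullstellensatz over $F_\ell$, it is well defined and additive up to $o(\eta_\ell)$. We set
\[
\mu(P)=\lim h_P(x_\ell)/\eta_\ell.
\]
If $P$ is very ample, then $\mu(P)>0$, again because $x_\ell$ is not $F_\ell$-rational.
\end{construction}

\section{A Height Inequality on Products}\label{sec:product}

Consider a system. For each $\ell$, let $w_\ell$ be a finite list of non-zero functions that generate $F_\ell(X_\ell)$. They are defined and non-zero at $x_\ell$. A polynomial in $w=(w_1,\dots,w_r)$ is \emph{small} if it has degree $O(a_\ell)$ in $w_\ell$ and its coefficient vector has affine height $o(R)$. Let $g$ be a tuple of small polynomials, of fixed length, with $g(\underline x)\neq0$. It defines a rational map from $Y$ to a projective space. We write $[g]$ for the pullback of $\mathcal O(1)$ to a modification of $Y$ that resolves this map.

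A line bundle $L$ on a modification of $Y$ is \emph{presented with height $\tau$} if, for some choice of $w$, there are two such tuples $u$ and $g$, where $u$ consists of \emph{monomials} with coefficient $1$, such that
\[
L\equiv[u]-[g],\qquad\tau=h(u(\underline x))-h(g(\underline x))+o(R).
\]
Presentations can be added by multiplying tuples. We extend the notion to $\IQ$-line bundles by allowing fixed denominators. For example, let $P$ be a line bundle on $Y_\ell$. Raising generating sections to the power $a_\ell$ shows that $a_\ell P$ is presented with height $\mu(P)R$.

\begin{proposition}\label{prop:product}
If $L$ is presented with height $\tau$ and $\vol(L)\gg\ba$, then $\lim\tau/R\geq0$.
\end{proposition}

We use two known results.

\emph{Absolute Siegel Lemma} (\cite[Theorem 5.2]{Zhang}, \cite[Lemme 4.7]{DP}). Let $W\subseteq\IQbar^M$ be a non-zero subspace defined by linear forms of height at most $\Lambda$. Then $W$ contains a non-zero vector of height at most $(M/\dim W)(\Lambda+\log M)+\log M$.

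\emph{Product Theorem} (\cite[Theorem 3.3]{Faltings}, \cite[Corollary]{Evertse}). Given $d_1,\dots,d_r$ and $\sigma>0$, there is a constant $c$ with the following property. Let $Q\neq0$ be a form over $\IQbar$ on $\prod\IP^{d_\ell}$, of multidegree $(e_\ell)$ with $e_1\geq c$ and $e_{\ell+1}\geq ce_\ell$. Assume that $Q$ has index at least $\sigma$ at a point $(z_\ell)$. This means that its Taylor coefficients of order $\alpha$ vanish whenever $\sum|\alpha_\ell|/e_\ell<\sigma$. Then some $z_\ell$ lies on a proper subvariety of $\IP^{d_\ell}$ of degree at most $c$ and height at most $c(h(Q)+\sum_je_j)/e_\ell$. (The case $r=1$ follows from the case $r=2$ by adding an unused factor $\IP^1$.)

\begin{proof}[Proof of Proposition \ref{prop:product}]
We may assume $L=[u]-[g]$ and $g_0(\underline x)\neq0$. After multiplying both tuples by $(1,w)$, the map given by $u$ is birational onto its image.

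Let $V_\ell$ be the affine model of $X_\ell$ with coordinates $w_\ell$, and let $V=\prod V_\ell$. Choose Noether normalizations $t_\ell:V_\ell\to\mathbb A^{d_\ell}$ over $F_\ell$. They are \'etale at the generic points $x_\ell$. The equations of integral dependence give numbers $C_{\ell,v}\geq1$ such that
\begin{equation}\label{eq:integral}
|t_\ell(z)|_v\leq1\ \Longrightarrow\ |w_\ell(z)|_v\leq C_{\ell,v},\qquad\sum_v\log C_{\ell,v}=o(\eta_\ell).
\end{equation}
For each $n$ we choose below a large integer $k$. All implied constants and all terms $o(R)$ are independent of $k$.

\emph{Auxiliary polynomials.} Let $\Sigma$ be the space of functions on $V$ spanned by the products of $k$ members of $u$. Choose a basis among these monomials. We have $\dim\Sigma\ll k^D\ba$. Consider the linear system
\begin{equation}\label{eq:system}
P_\beta\,g_0^k=P_0\,g_\beta^k\ \text{ on }V\quad\text{for all }\beta,\qquad P_\beta\in\Sigma,
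\end{equation}
which has $M\ll k^D\ba$ unknowns. Since $u$ is birational, $\Sigma$ has codimension $o(k^D)$ in $H^0(k[u])$ as $k\to\infty$ with $n$ fixed. Each section $\varsigma$ of $kL$ with $\varsigma g_\beta^k\in\Sigma$ for all $\beta$ gives a solution. For a suitable large $k$, the space of solutions therefore has dimension $\gg k^D\ba$.

It suffices to impose \eqref{eq:system} at the points of $V$ whose $t$-coordinates are roots of unity, because these are Zariski dense. By \eqref{eq:integral}, the resulting linear forms have height $k\cdot o(R)$. The Absolute Siegel Lemma gives a non-zero solution $(P_\beta)$ of height $k\cdot o(R)$. Necessarily $P_0\neq0$ on $V$.

\emph{The index.} Expand $P_0$ at $\underline x$ in the local coordinates $t-t(\underline x)$, and write $\partial^\alpha P_0(\underline x)$ for its Taylor coefficients. Among the non-zero ones, choose one that minimizes
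\[
\iota=\sum_\ell|\alpha_\ell|/(ka_\ell).
\]
We claim that $\lim\iota=0$. Let $Q\in\IQbar[t]$ be the norm of $P_0$. It is non-zero, and its degree in $t_\ell$ is at most $e_\ell=c'ka_\ell$ for a fixed integer $c'$. Bounding $Q$ on unit polydiscs by \eqref{eq:integral} gives $h(Q)=k\cdot o(R)$. The function $Q/P_0$ is integral over $\IQbar[t]$, hence regular at the smooth point $\underline x$. So $Q$ has index at least $\iota/c'$ at $t(\underline x)$. If $\lim\iota>0$, then the Product Theorem places some $t_\ell(x_\ell)$ on a proper subvariety of bounded degree and height $o(R)/a_\ell=o(\eta_\ell)$. Such a subvariety is defined over $F_\ell$. This contradicts the fact that $x_\ell$ is generic over $F_\ell$.

\emph{The height.} By \eqref{eq:system} and the minimality of $\alpha$,
\[
\partial^\alpha P_\beta(\underline x)=\partial^\alpha P_0(\underline x)\,(g_\beta(\underline x)/g_0(\underline x))^k.
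\]
Thus the tuple $(\partial^\alpha P_\beta(\underline x))_\beta$ has height $kh(g(\underline x))$. We now bound this height from above.

Let $\omega$ be a member of $w_\ell$, and put $z=\omega/\omega(x_\ell)-1$ and $t'=t_\ell-t_\ell(x_\ell)$. The minimal polynomial of $\omega$ over $F_\ell[t_\ell]$ has non-zero derivative at $x_\ell$. It can therefore be rewritten as $z=\sum b_{\gamma,i}t'^\gamma z^i$, with boundedly many coefficients, all of height $O(\eta_\ell)$, and with $b_{0,0}=b_{0,1}=0$. Solving recursively gives Eisenstein's estimate: the coefficient of $t'^\gamma$ in $1+z$ has absolute value at most $\rho_{\ell,v}^{|\gamma|}$, where $\rho_{\ell,v}\geq1$ and $\sum_v\log\rho_{\ell,v}=O(\eta_\ell)$.

For a monomial $\mathfrak m$ in our basis of $\Sigma$, this yields
\[
|\partial^\alpha\mathfrak m(\underline x)|_v\leq|\mathfrak m(\underline x)|_v\prod_\ell\rho_{\ell,v}^{|\alpha_\ell|}
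\]
at finite places. At infinite places there is an additional factor $\prod_\ell2^{O(ka_\ell)+|\alpha_\ell|}$. Summing over all places, we obtain
\[
kh(g(\underline x))\leq kh(u(\underline x))+k\cdot o(R)+O\Big(\sum_\ell|\alpha_\ell|\eta_\ell\Big).
\]
The last sum equals $\iota kR=k\cdot o(R)$.
\end{proof}

\section{Line Bundles and Intersection Numbers}\label{sec:intersection}

\subsection{Toric classes}
Let $Y$ be a smooth projective variety with a simple normal crossings divisor $\bigcup_kD_k$, and suppose that the complement maps to a semiabelian variety $G$. The induced map to $A$ extends to $Y$, and we denote it by $\pi$ as well. There are cocharacters $\nu_k$ of $T$ such that $s_\chi$ has divisor $\sum_k\langle\chi,\nu_k\rangle D_k$ on $Y$. For a set $\sigma$ of indices, put $Y_\sigma=\bigcap_{k\in\sigma}D_k$.

On a suitable modification, the zeros and the poles of $s_\chi$ are disjoint Cartier divisors. They are numerically equivalent, and hence nef. We write $M_\chi$ for the polar divisor and extend this notation to rational $\chi$ by homogeneity. The next lemma is a version of the displacement rule of Fulton and Sturmfels \cite{FS}.

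\begin{lemma}\label{lem:displacement}
Let $\chi_1,\dots,\chi_i$ be characters and put $u_k=(\langle\chi_j,\nu_k\rangle)_j\in\IZ^i$. Let $c_\sigma$ be the cone spanned by $(u_k)_{k\in\sigma}$, and let $\rho\in\IR^i$ lie in no proper subspace spanned by some of the $u_k$. For every product $\gamma$ of $\dim Y-i$ divisor classes on $Y$,
\[
M_{\chi_1}\cdots M_{\chi_i}\cdot\gamma=\sum_{|\sigma|=i,\ \rho\in c_\sigma}|\det(u_k)_{k\in\sigma}|\,(\gamma\cdot Y_\sigma).
\]
\end{lemma}

\begin{proof}
Choose a smooth projective fan $\Delta$ in $\IR^i$ such that all orthants and all $c_\sigma$ are unions of cones of $\Delta$. Push $G$ out along $(\chi_1,\dots,\chi_i)$ and compactify the resulting $\Gm^i$-bundle over $A$ by means of $\Delta$. Let $Y'$ be the normalized graph of the rational map from $Y$ to this compactification. Let $\tau\ni\rho$ be a maximal cone of $\Delta$.

The boundary divisors of the compactification satisfy the Stanley--Reisner relations of $\Delta$. They satisfy the linear relations numerically, because $Q_\chi\equiv0$. In the Chow ring of the toric variety, the product of the polar divisors of the coordinates is the class of a point. By the presentation of that ring \cite[Section 5.2]{Fulton}, we may thus replace $M_{\chi_1}\cdots M_{\chi_i}$ by the product of the $i$ boundary divisors that belong to the rays of $\tau$.

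Near a point of $Y$ that lies on exactly the divisors $D_k$ with $k\in\sigma$, the map to $\Gm^i$ is a monomial map in local coordinates, multiplied by units. So $Y'\to Y$ is locally the toric modification that subdivides $\IR_{\geq0}^\sigma$ by the preimages of the cones of $\Delta$. Each cone of this subdivision maps onto a cone of $\Delta$. By Carath\'eodory's theorem, the minimal cones that map onto $\tau$ correspond to the subsets $\sigma'\subseteq\sigma$ with $|\sigma'|=i$ and $\tau\subseteq c_{\sigma'}$. The last condition is equivalent to $\rho\in c_{\sigma'}$.

Hence the $i$ divisors meet properly on $Y'$, and the components of their intersection map birationally onto the components of these $Y_{\sigma'}$. Transversally to such a component, the map to the chart $\mathbb A^i$ of $\tau$ is a finite toric morphism of degree $|\det(u_k)_{k\in\sigma'}|$ with one point above the origin. That degree is the intersection multiplicity.
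\end{proof}

The same local description shows that the preimage in $Y'$ of a stratum of codimension $j$ has codimension at least $j$. Take for $Y$ a resolution of a compactified subvariety of $G$, and for the $\chi_j$ a basis of the characters. Then the closure of this subvariety meets all strata properly, as asserted in the introduction.

\subsection{The bundles attached to a rational homomorphism}
We return to a system. Let $\phi:\cG\to\Gm^t\times A'$ be a rational homomorphism, with toric components $\chi_1,\dots,\chi_t$ and abelian component $\psi$. Fix a symmetric line bundle $N$ on $A'$ that gives a projectively normal embedding. On modifications of $Y$, we define the nef $\IQ$-line bundles
\[
L(\phi)=\sum_jM_{\chi_j}+\pi^\ast\psi^\ast N,\qquad
L_a(\phi)=L\big(\phi\circ(\langle a_1\rangle\times\dots\times\langle a_r\rangle)\big).
\]
Up to normalization and numerical equivalence, $L(\phi)$ is the bundle used in \cite{Kuehne}. Note that each $\sqrt{a_\ell}$ is an integer.

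Let $E\neq0$ be an effective divisor on $Y_1$. Choose very ample bundles $H_\ell$ on $Y_\ell$ such that $H_1+E$ is globally generated. Put $H=\sum H_\ell$, $H_a=\sum a_\ell H_\ell$ and $E_a=a_1E$. Define
\[
e(E)=\max_\sigma\big(|\sigma|+\dim\pi(E\cap Y_{1,\sigma})\big)+d_2+\dots+d_r.
\]
Here $\sigma$ runs over the sets of boundary components of $Y_1$ such that $E\cap Y_{1,\sigma}\neq\emptyset$ and $(\nu_k)_{k\in\sigma}$ is linearly independent. The empty set is allowed. The \emph{rank on $X$} of a real homomorphism $\phi$ is the generic dimension of $d\phi(T_zX)$ for $z\in X(\IC)$.

\begin{lemma}\label{lem:numbers}
\begin{enumerate}
\item[(a)] For fixed rational $\phi$, every intersection product of $D$ factors taken from $L_a(\phi),H_a,E_a$ equals $\ba$ times the corresponding product of $L(\phi),H,E$.
\item[(b)] The number $L(\phi)^mH^{D-1-m}E$ is bounded when $\phi$ stays bounded. It vanishes if $m>e(E)$.
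\item[(c)] Let $\phi_0$ be a real homomorphism of rank $\nu$ on $X$. Then $L(\phi)^\nu H^{D-\nu}$ has a positive lower bound for the rational $\phi$ in some neighborhood of $\phi_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expand the products and apply Lemma \ref{lem:displacement}. A set $\sigma$ of boundary components of $Y$ is a union of sets $\sigma_\ell$ coming from the factors.

(a) The rescaling multiplies $u_k$ by $a_\ell$ if $D_k$ comes from $Y_\ell$. It preserves the cones $c_\sigma$ and multiplies the determinant by $\prod a_\ell^{|\sigma_\ell|}$. On the remaining divisor classes it acts as the ring automorphism of $H^\ast(Y,\IR)=\bigotimes H^\ast(Y_\ell,\IR)$ that multiplies $H^j(Y_\ell,\IR)$ by $a_\ell^{j/2}$. So it multiplies $\gamma\cdot Y_\sigma$ by $\prod a_\ell^{d_\ell-|\sigma_\ell|}$.

(b) Boundedness is clear from the formula. Suppose that a term with $i$ toric factors is non-zero. Then the $\nu_k$ with $k\in\sigma$ are independent, and the image of $E\cap Y_\sigma$ in the abelian quotient of $\cG$ has dimension at least $m-i$. Hence
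\[
m-i\leq\dim\pi(E\cap Y_{1,\sigma_1})+\sum_{\ell\geq2}(d_\ell-|\sigma_\ell|).
\]
Since $i=\sum|\sigma_\ell|$, this gives $m\leq e(E)$.

(c) This is the argument of \cite[Sections 5--7]{Kuehne}. On $\cG(\IC)$ consider
\[
\omega(\phi)=\frac12\sum_jdd^c\log(1+e^{2\lambda_{\chi_j}})+\pi^\ast\psi^\ast c_1(N),
\]
where $c_1(N)$ is the invariant Chern form. This form is defined for real $\phi$ and depends continuously on $\phi$. Its $j$-th summand is a positive function times $\sqrt{-1}\,\partial\lambda_{\chi_j}\wedge\overline\partial\lambda_{\chi_j}$. So $\omega(\phi)$ is semipositive with kernel $\ker d\phi$.

For rational $\phi$, the $j$-th potential differs by a bounded function from the Weil function $\max\{0,\lambda_{\chi_j}\}$ of $M_{\chi_j}$. Thus $\omega(\phi)$ is the curvature, away from the boundary, of a locally bounded semipositive metric on $L(\phi)$. By Bedford--Taylor theory \cite{BT}, $L(\phi)^\nu H^{D-\nu}$ is at least the integral of $\omega(\phi)^\nu\wedge\omega_H^{D-\nu}$ over any open set away from the boundary, where $\omega_H$ is a K\"ahler form in the class of $H$. Take a small ball on which $\omega(\phi_0)$ has rank $\nu$, and use continuity.
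\end{proof}

\begin{lemma}\label{lem:presented}
For fixed rational $\phi$, the bundle $L_a(\phi)$ is presented with a height $\tau\leq c\,\hhat(\phi\xi)$, where $c$ does not depend on $\phi$.
\end{lemma}

\begin{proof}
We treat the summands separately and may assume that each is integral.

Let $\chi=(\chi^{(\ell)})_\ell$ be a toric component and $\chi_a=(a_\ell\chi^{(\ell)})_\ell$. Take tuples $p^{(\ell)},q^{(\ell)}$ for $\chi^{(\ell)}$ as in \eqref{eq:pq}. Divide both by one section to obtain functions on $X_\ell$, and discard the zero entries. Let $p$ be the tuple of all monomials $\prod_\ell(p^{(\ell)}_{j_\ell})^{a_\ell}$, and define $q$ likewise. Then $M_{\chi_a}\equiv[(p,q)]-[p]$. By \eqref{eq:pq}, the height of this presentation is
\[
\sum_v\max\{0,\lambda_{\chi_a,v}(\underline x)\}+O\Big(\sum_\ell a_\ell\Big).
\]

Now write $\psi=\sum\psi_\ell$, and put $\psi^\epsilon=\sum\epsilon_\ell\sqrt{a_\ell}\,\psi_\ell$ for $\epsilon\in\{\pm1\}^r$. The parallelogram law gives
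\[
(\psi^{(1,\dots,1)})^\ast N\equiv2^r\sum_\ell a_\ell\psi_\ell^\ast N-\sum_{\epsilon\neq(1,\dots,1)}(\psi^\epsilon)^\ast N,
\]
and the same identity holds for N\'eron--Tate heights. The first sum is given by monomials in the projective coordinates of the maps $\psi_\ell\circ\pi$. Doubling on $A'$ is given by quartic forms without common zero. Iterating them, we express multiplication by $\sqrt{a_\ell}$ through forms of degree $a_\ell$ and height $O(a_\ell)$. The signed sum $(A')^r\to A'$ is given by fixed tuples of forms on finitely many open sets that cover $(A')^r$. Choosing one that is valid at our point, we represent $\psi^\epsilon\circ\pi$ by a tuple of small polynomials that does not vanish at $\underline x$. Passing from Weil to N\'eron--Tate heights costs $O(\sum a_\ell)=o(R)$.
\end{proof}

\section{Relations and Ax's Theorem}\label{sec:relations}

A \emph{relation} of a system is a fixed real homomorphism $\phi:\cG\to G'$ with $\hhat(\phi\xi)=o(R)$. Only the toric and abelian parts of $G'$ matter, so we may take $G'=\Gm^t\times A'$.

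\begin{proposition}\label{prop:key}
Let $\phi_0$ be a relation of rank $\nu$ on $X$, and let $E$ be an effective divisor on $Y_1$ with $\mu(E)>0$. Then $\nu\leq e(E)$. In particular, every relation has rank less than $D$ on $X$.
\end{proposition}

\begin{proof}
We first note that every nef $\IQ$-line bundle $P$ on a modification of $Y$ satisfies
\begin{equation}\label{eq:morse}
\vol(P-E_a)\geq P^D-D\,(P+H_a)^{D-1}E_a.
\end{equation}
Indeed, for sufficiently divisible $k$, the restriction sequences give
\[
h^0(kP-kE_a)\geq h^0(kP)-\sum_{0\leq j<k}h^0(E_a,kP-jE_a).
\]
As $jE_a+kH_a$ is globally generated, each term of the sum is at most $h^0(E_a,k(P+H_a))$. Asymptotic Riemann--Roch for nef bundles \cite[Corollary 1.4.41]{Laz} yields \eqref{eq:morse}.

Assume $\nu>e(E)$. Take fixed rational numbers $0<\theta\leq1\leq K$ and a fixed rational $\phi$ close to $\phi_0$. Apply \eqref{eq:morse} to $P=KL_a(\phi)+\theta H_a$. By Lemma \ref{lem:numbers},
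\[
\vol(KL_a(\phi)+\theta H_a-E_a)\geq\big(c_1K^\nu\theta^{D-\nu}-c_2K^{e(E)}\big)\,\ba,
\]
where $c_1,c_2>0$ do not depend on $K$, $\theta$ or $\phi$. Choose $K$, depending only on $\theta$, such that the bracket is positive. By \eqref{eq:hhat}, we have $\hhat(\phi\xi)\ll|\phi-\phi_0|R+o(R)$. Lemma \ref{lem:presented} and Proposition \ref{prop:product} therefore give
\[
c_3K|\phi-\phi_0|+\theta\sum_\ell\mu(H_\ell)-\mu(E)\geq0,
\]
with $c_3$ independent of $\phi$. Let first $\phi\to\phi_0$ and then $\theta\to0$. We obtain $\mu(E)\leq0$, a contradiction.

For the last assertion, take a general hyperplane section $E$ of $Y_1$. It meets all $Y_{1,\sigma}$ properly, so $e(E)\leq D-1$.
\end{proof}

We use Ax's Theorem \cite[Theorem 1 and Corollary 1]{Ax} in the following form. Let $C$ be a complex semiabelian variety and $\mathfrak u\subseteq\Lie C$ a subspace. Let $\mathcal K$ be an irreducible analytic germ at $0$ in $\exp(\mathfrak u)$ whose Zariski closure $W$ generates $C$. Then
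\begin{equation}\label{eq:ax}
\dim C\leq\dim W+\dim\mathfrak u-\dim\mathcal K.
\end{equation}

\begin{proposition}\label{prop:submersive}
The rank on $X$ of a relation $\phi$ equals $\dim d\phi(\Lie\cS)$.
\end{proposition}

\begin{proof}
Put $\mathfrak n=\ker d\phi$. Let $\cC=\prod C_\ell\subseteq\cS$ be a maximal product of connected algebraic subgroups such that $\Lie\cC\subseteq T_zX+\mathfrak n$ for general $z\in X$. Since $T_zX\subseteq\Lie\cS$, we have to show that $\cC=\cS$. Suppose otherwise.

Let $X'=\prod X'_\ell$ and $\mathfrak n'$ be the images of $X$ and $\mathfrak n$ modulo $\cC$. By Lemma \ref{lem:projector}(b), we can compose $\phi$ with a real endomorphism whose differential has kernel $d\phi(\Lie\cC)$. The composite descends to a real homomorphism $\phi'$ on $\cG/\cC$ with $\ker d\phi'=\mathfrak n'$. If $C_\ell=S_\ell$, then $X'_\ell$ is a point and the image of $x_\ell$ has height $o(\eta_\ell)$. The images of the other $x_\ell$ are not $F_\ell$-rational. They form a system, and $\phi'$ restricts to a relation of it. By Proposition \ref{prop:key}, $T_zX'\cap\mathfrak n'\neq0$ at all smooth points $z$.

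For each $\ell$ and each connected algebraic subgroup $C\subseteq S_\ell/C_\ell$, the condition
\begin{equation}\label{eq:inclusion}
\Lie C\subseteq T_zX'+\mathfrak n'
\end{equation}
defines a constructible subset of $X'$. There are countably many such subsets. Choose a very general smooth point $z$, which lies in none of those that are not dense. For some $\ell$, the space $T_{z_\ell}X'_\ell$ meets
\[
\mathfrak u=\Lie(G_\ell/C_\ell)\cap\Big(\mathfrak n'+\sum_{j\neq\ell}T_{z_j}X'_j\Big)
\]
in some dimension $\kappa>0$. As $z$ is general, this dimension does not change when $z_\ell$ moves slightly. By the constant rank theorem, $X'_\ell$ contains a $\kappa$-dimensional smooth germ in $z_\ell+\exp(\mathfrak u)$ through $z_\ell$. Let $W$ be its Zariski closure and let $C\neq0$ be the group generated by $W-z_\ell$.

The space $T_{z_\ell}X'_\ell\cap\Lie C$ has dimension at least $\dim W$, and it meets $\mathfrak u\cap\Lie C$ in dimension at most $\kappa$. By \eqref{eq:ax}, these two spaces span $\Lie C$. So \eqref{eq:inclusion} holds at $z$, and hence on a dense open subset of $X'$. Replacing $C_\ell$ by the preimage of $C$ contradicts the maximality of $\cC$.
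\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Reductions}
Suppose that the theorem is false. There are only countably many connected algebraic subgroups of $G$, and we enumerate the non-zero ones. For each $n$, choose a counterexample $(f,s,b,x)$ with $c=n$ and with $\mathcal B$ consisting of the first $n$ subgroups (or all of them, if there are fewer). We may take $s$ fixed and one coefficient of $f$ equal to $1$. It suffices to find a fixed $B\neq0$ with $h_{G/B}(x)=O(\eta_0)$ for which the asserted dimension inequalities hold over $\Omega$. They then hold for almost all $n$, which is a contradiction.

The elements of $\Omega$ of height $O(\eta_0)$ form an algebraically closed field $F_0$, over which $Z$ and $Z^\sharp$ are defined. Put $R=h(x)$, so that $R/\eta_0\to\infty$.

We build a system as in \cite[Section 2]{OpenAI}. Start with $G_1=G$ and $x_1=x$. Given $x_\ell\in G_\ell(\Omega)$, stop if $h(x_\ell)=O(\eta_0)$. Otherwise, let $a_\ell$ be the largest power of $4$ not exceeding $R/h(x_\ell)$, and define $\eta_\ell,F_\ell,X_\ell,S_\ell$ as in Construction \ref{con:system}. Let $x_{\ell+1}$ be the image of $x_\ell$ in $G_{\ell+1}=G_\ell/S_\ell$. It is $F_\ell$-rational, so $h(x_{\ell+1})=o(\eta_\ell)$.

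Since $S_\ell\neq0$, the process stops at some $G_{r+1}=G/B$, where $r\geq1$ and $B$ is connected and non-zero. By construction, $h_{G/B}(x)=O(\eta_0)$. From $F_0(x_{\ell+1})\subseteq F_\ell$ we get, by descending induction,
\begin{equation}\label{eq:trdeg}
\operatorname{trdeg}_{F_0}F_0(x_\ell)\geq d_\ell+\dots+d_r.
\end{equation}

\subsection{Constructing a relation}

\begin{lemma}\label{lem:relation}
The system has a relation whose rank on $X$ is at least $s-\codim_G(B)$.
\end{lemma}

\begin{proof}
Put $S_{r+1}=G/B$, $a_{r+1}=R/\eta_0$ and $\cS^+=\cS\times S_{r+1}$. For $\ell\leq r+1$, choose fixed real left inverses $\varrho_\ell:G_\ell\to S_\ell$ of the inclusions. Let $\varrho:G\to\cS^+$ have as its $\ell$-th component the projection to $G_\ell$ followed by $\langle a_\ell\rangle\varrho_\ell$. It is triangular with respect to the kernels of these projections, so it is an invertible real homomorphism.

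The element $\xi^+=\varrho(x-b)$ has $\hhat(\xi^+)=O(R)$. For $\ell\leq r$, its $\ell$-th component differs from $\varrho_\ell\langle a_\ell\rangle x_\ell$ by an element of height $O(a_\ell\eta_0)=o(R)$.

The point $x-b$ lies in the kernel of a surjective homomorphism from $G$ to a semiabelian variety of dimension at least $s$. Compose it with $\varrho^{-1}$ and apply Lemma \ref{lem:projector}(a). We obtain idempotents $p_n$ of $\cS^+$, of rank at least $s$ and in a fixed compact set, with $p_n\xi^+=0$. Their limit $p$ has rank at least $s$, because the rank of an idempotent is its trace. By \eqref{eq:hhat}, $\hhat(p\xi^+)=o(R)$.

By Lemma \ref{lem:projector}(b), there is a $p'$ with $\ker dp'=dp(\Lie S_{r+1})$. Then $p'p$ vanishes on $S_{r+1}$, and its differential has rank at least $s-\codim_G(B)$ on $\Lie\cS$. Hence $p'p\circ(\varrho_1\times\dots\times\varrho_r)$ is a relation. Its rank on $X$ is as required by Proposition \ref{prop:submersive}.
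\end{proof}

\subsection{Bounds on dimensions}
Assume first that $x\in Z$. The closed set $Z\cap(x+B)$ is defined over $F_0$ and contains $x$. By \eqref{eq:trdeg}, its dimension at $x$ is at least $D$. Proposition \ref{prop:key} and Lemma \ref{lem:relation} give $D>\max\{0,s-\codim_G(B)\}$. This proves \eqref{eq:exact}, and with it \eqref{eq:main}.

Assume now that $x\notin Z$. We choose $Y_1$ above the closure of $X_1$ in the given $\Gbar$, in such a way that $f$ generates an invertible subsheaf $\mathcal O(\delta)(-E)$ of $\mathcal O(\delta)$. The effective divisor $E$ maps into $Z$, and
\[
\mu(E)=\lim h_Z(x)/h(x)\geq\varepsilon.
\]
By Proposition \ref{prop:key} and Lemma \ref{lem:relation}, $e(E)\geq\max\{0,s-\codim_G(B)\}$. The following lemma therefore completes the proof.

\begin{lemma}
We have $e(E)\leq\dim(Z^\sharp\cap(x+B))$.
\end{lemma}

\begin{proof}
Let $\sigma$ attain the maximum in the definition of $e(E)$. The cocharacters $\nu_k$ with $k\in\sigma$ generate a subtorus $T'$ of dimension $|\sigma|$. All cocharacters $\nu_k$ of $Y_1$ take values in $S_1$, because $X_1\subseteq x+S_1$.

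Let $y\in E\cap Y_{1,\sigma}$, and let $z_k$ be local equations of all the boundary components through $y$. Subtract $\sum_k\nu_k(z_k)$ from the rational map $Y_1\dashrightarrow G$. A local trivialization of $G\to A$ shows that the difference is regular at $y$. Its value $y'$ lies in $x+S_1$ and has $\pi(y')=\pi(y)$.

Let $G/T_O$ be the stratum of $\Gbar$ that contains the image of $y$. In our trivialization, every character $\chi$ that is trivial on $T_O$ pulls back to a unit at $y$. Therefore $\langle\chi,\nu_k\rangle=0$ for all components through $y$, and $\chi$ has the same value at $y$ and at $y'$. This means that $T'\subseteq T_O$ and that $q_O(y')$ is the image of $y$, which lies in $Z$. Hence $y'+T'\subseteq Z^\sharp\cap(x+S_1)$. Letting $y$ vary, we find
\[
\dim(Z^\sharp\cap(x+S_1))\geq|\sigma|+\dim\pi(E\cap Y_{1,\sigma}).
\]
The set on the left is the fiber above $x_2\in G_2$ of $Z^\sharp\cap(x+B)$, and the latter is defined over $F_0$. By \eqref{eq:trdeg}, $x_2$ has transcendence degree at least $d_2+\dots+d_r$ over $F_0$. Adding the two bounds proves the lemma.
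\end{proof}

\section{Applications and Examples}\label{sec:applications}

\begin{proof}[Proof of Theorem \ref{thm:pencil}]
Choose a second compactification $\Gbar{}'$ in which the closure $\overline C$ meets all strata properly. Put $Z'=Z\times\overline C\subseteq\Gbar\times\Gbar{}'$, so that $\dim(Z')^\sharp\leq\dim G-1$. The point $x=(nP,P)$ lies in a subgroup of $G^2$ of codimension $\dim G$. Since $P\in C$, we have $h_{Z'}(x)=h_Z(nP)+O(1)$. Moreover, $h(P)\ll1+h(nP)$ and $1+h(x)\asymp1+h(nP)$.

Suppose that $h_Z(nP)>\varepsilon h(nP)$ and that $h(P)$ is large. By Theorem \ref{thm:main}, $x$ has bounded height in one of finitely many non-zero quotients of $G^2$. Write the quotient map as $(y,z)\mapsto\varphi_1(y)+\varphi_2(z)$. A non-zero homomorphism $\varphi$ is non-constant on $C$, so $\hhat(\varphi(P))\asymp h(P)$ when $h(P)$ is large. If $\varphi_1=0$, then $\varphi_2\neq0$ and $h(P)$ is bounded. If $\varphi_1\neq0$, then \eqref{eq:hhat} gives
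\[
nh(P)\ll\hhat(n\varphi_1(P))\ll1+\hhat(\varphi_2(P))\ll h(P),
\]
and $n$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lacunary}]
We may assume that the exponent vector is non-zero. The point $x$ lies in $G^{[t-1]}$, and its height is large when $h(\alpha)$ is large. Suppose that $h_Z(x)>\varepsilon h(x)$. By Theorem \ref{thm:main}, one of finitely many non-trivial characters $(m_1,\dots,m_t)$ has bounded height at $x$. That height is $|\sum m_in_i|\,h(\alpha)$. For large $h(\alpha)$, this forces $\sum m_in_i=0$.
\end{proof}

\begin{example}\label{ex:codim}
The condition $s>\dim Z^\sharp$ cannot be weakened. Let $Z\subset\IP^2$ be the closure of the line $z_1+z_2=1$ in $\Gm^2$. Then $\dim Z^\sharp=1$ and $h_Z=h$ outside $Z$. The points $(2^j,2^{j^2})$ lie in $G^{[1]}$, and their heights tend to infinity in every non-zero quotient.
\end{example}

\begin{example}\label{ex:cosets}
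There may be infinitely many exceptional cosets. Let $Z\subset\IP^2\times\IP^1$ be the closure of the curve $z_1+z_2=1$, $z_3=1$ in $\Gm^3$. Then $\dim Z^\sharp=1$. For $j\geq2$, let $\alpha_j\in(0,1)$ satisfy $\alpha_j+\alpha_j^j=1$. The points $x=(\alpha_j,\alpha_j^j,\alpha_j^n)$ lie in $G^{[2]}$. In the Segre embedding, $h_Z(x)/h(x)\to1$ as $n\to\infty$. For each $j$, these points are Zariski dense in a different coset of $\{1\}^2\times\Gm$. The heights of these cosets are bounded, in accordance with Theorem \ref{thm:main}.
\end{example}

\end{document}
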